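\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\rad}{\mathfrak r}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}

\title[Birational symmetries of rigid geometric structures]
{Birational symmetries of rigid geometric structures and flat connections}
\author{Claude}
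\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any group or semigroup of dominant rational self-maps of a
projective manifold, with no nonconstant invariant rational function. We prove
that $\Gamma$ preserves a rational rigid geometric structure if and only if its
action is a quotient of an affine action on a quasi-projective homogeneous
manifold $\Lambda\backslash G$. This answers the birational form of the
classification problem of D'Ambra and Gromov. Without any rigidity assumption, we
prove that every $\Gamma$-invariant flat connection, regular or not, has a
virtually solvable Galois group.
\end{abstract}

\maketitle

\section{Introduction}

An isometry of a rigid geometric structure, such as a connection or a
pseudo-Riemannian metric, is determined by a finite jet at one point. D'Ambra and
Gromov conjectured that rigid structures with a sufficiently large isometry group
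can be essentially classified; see \cite{DG} and the survey \cite{Mel}. The
expected examples are affine actions on double coset spaces
$\Lambda\backslash G/H$. When the group has a dense orbit, the structure is
locally homogeneous on a dense open set \cite{Gr}, and there is a meromorphic
version of this theorem \cite{Du}. The difficulty is to pass from a local model
to a global one.

This paper solves the problem in complex birational geometry, in every dimension
and for arbitrary groups. Both the structure and the maps are allowed to have
poles. We make no claim about smooth actions on compact manifolds.

Varieties are complex and irreducible unless otherwise stated. A semigroup
$\Gamma$ of dominant rational self-maps of $X$ is called \emph{dense} if
$\C(X)^\Gamma=\C$. This is the algebraic counterpart of having a dense orbit; see
\cite{AC}. Semigroups contain the identity.

\subsection{Classification of rigid actions}
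Let $X$ be smooth of dimension $n\geq1$. Let $R_l$ be its bundle of $l$-frames, a
principal bundle under the group $D_l$ of $l$-jets of automorphisms of
$(\C^n,0)$. A \emph{rational geometric structure} is an equivariant rational map
from some $R_l$ to a variety with an algebraic $D_l$-action. It has prolongations
to all higher frame bundles. It is \emph{rigid} if, for all large $l$, the
stabilizer in $D_l$ of a general value of the prolongation injects into
$D_{l-1}$. It suffices to check this for one $l\geq 2$ \cite{Gr}. Meromorphic
metrics, affine and projective connections, and conformal structures in dimension
at least three are rigid.

A \emph{rational parallelism} on a variety $P$ is a Lie algebra $\g$ of rational
vector fields such that $\g\otimes\C(P)\to\Der\C(P)$ is bijective. A dominant
rational self-map $f$ is \emph{affine} if there is an automorphism $\alpha$ of
$\g$ such that
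\begin{equation}\label{E:affine}
 \xi(\varphi\circ f)=(\alpha(\xi)\varphi)\circ f
 \qquad\text{for all }\xi\in\g,\ \varphi\in\C(P).
\end{equation}
When $\alpha$ is the identity we say that $f$ \emph{commutes} with $\g$. A
parallelism on a smooth quasi-projective variety $M$ is \emph{complete} if its
vector fields are regular, span every tangent space, and have complete flows.
Then $M=\Lambda\backslash G$ as a complex manifold, where $G$ is the simply
connected Lie group of $\g$ and $\Lambda$ is discrete. Affine maps of $M$ are
regular and have the form $\Lambda g\mapsto\Lambda\gamma\alpha(g)$; see
Lemma~\ref{L:extension}.

\begin{thm}\label{THM:A}
Let $\Gamma$ be a dense semigroup of dominant rational self-maps of a projective
manifold $X$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ preserves a rational rigid geometric structure.
\item There are a variety $M=\Lambda\backslash G$ with a complete parallelism
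$\g$ and a linear algebraic group $H$ of affine automorphisms of $M$, with
$\Lie(H)\subset\g$, such that $\C(X)=\C(M)^H$ and every element of $\Gamma$ is
induced by an affine map of $M$.
\end{enumerate}
Moreover, one can take $\Lambda$ virtually nilpotent, with a finite \'etale cover
of $M$ that is a tower of fibrations whose general fibers are vector groups,
algebraic tori, abelian varieties, or quotients of semisimple groups by finite
subgroups.
\end{thm}

We call a dense semigroup \emph{primitive} if it preserves no rational fibration
$X\dashrightarrow Y$ with $0<\dim Y<\dim X$. For these the list is short.

\begin{thm}\label{THM:B}
If a primitive semigroup $\Gamma$ preserves a rational rigid geometric structure
on $X$, then up to birational conjugacy one of the following holds.
\begin{enumerate}
\item $X$ is homogeneous under a linear algebraic group containing $\Gamma$.
\item $X$ is the quotient of an algebraic torus or an abelian variety by a finite
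group, and every element of $\Gamma$ is induced by an isogeny followed by a
translation.
\end{enumerate}
\end{thm}

The classification for curves goes back to Ritt \cite{Ri} and, in terms of
invariant structures, to Casale \cite{Cas}; see also \cite{MU}. Favre and Pereira
treat maps preserving a web on a surface \cite{FP}. For results on structures
without poles we refer to \cite{Du}.

\begin{remark}
One cannot require $\Lambda$ to be virtually abelian. Let $X$ be the complement of
the zero section in a nondegenerate line bundle $L$ on an abelian variety $A$.
Let $M$ be its pull-back to the bundle of connections on $L$, which is isomorphic
to the universal vector extension of $A$. The invariant forms of this extension
and the connection form define a complete Heisenberg parallelism on $M$, and all
automorphisms of $X$ lift to affine maps. Taking for $A$ a power of an elliptic
curve with complex multiplication gives rigid actions of arithmetic subgroups of
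$\mathrm U(p,q)$, extended by $\C^*$.
\end{remark}

\subsection{Completeness of parallelisms}
Both theorems come from the following statement, applied on a frame bundle.

\begin{thm}\label{THM:C}
Let $\g$ be a rational parallelism on $P$. If a dense semigroup commutes with
$\g$, then $\g$ is complete on a birational model of $P$, and this model has a
virtually nilpotent fundamental group.
\end{thm}

In \cite{BC} and \cite{CLPT}, a transitive Lie algebra of rational vector fields
is pulled back from an algebraic homogeneous space under hypotheses on the Lie
algebra and its isotropy. The map obtained there can be ramified. In
Theorem~\ref{THM:C} the Lie algebra is arbitrary, and the symmetries force the
map to be birational.

\subsection{Invariant flat connections}
The semisimple part of $\g$ is controlled by the next theorem. In it, $\Gamma$ is
not assumed to preserve any rigid structure.

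\begin{thm}\label{THM:D}
Let $\Gamma$ be a dense semigroup acting on $X$. Let $E$ be a rational flat
connection on $X$, with arbitrary singularities, such that $f^*E$ is birationally
gauge equivalent to $E$ for all $f\in\Gamma$. Then the differential Galois group
of $E$ is virtually solvable.
\end{thm}

\begin{cor}\label{C:consistent}
Let $f$ be a dominant rational self-map of $X$ with no nonconstant invariant
rational function. Let $y$ be a meromorphic germ at a fixed point where $f$ is
holomorphic. If the derivatives of $y$ span a finite-dimensional space over
$\C(X)$, and so do the germs $y\circ f^i$, $i\geq0$, then $y$ is Liouvillian.
\end{cor}

In one variable, for $f(x)=qx$, $x^q$ or $x+1$, the functions satisfying both a
linear differential and a linear difference equation were determined by Ramis,
B\'ezivin, and Sch\"afke and Singer; see \cite{SS} and its references. The
corollary applies to every variety and every map with a dense orbit.
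Theorem~\ref{THM:D} also shows that the first integrals given by a transversely
homogeneous structure invariant under a dense semigroup are Liouvillian, in any
codimension. Codimension one is treated, with a finer conclusion, in
\cite{LPRT}.

For monodromy groups we use the Shafarevich map, as in \cite{LPRT}, together with
a theorem of Cadorel, Deng and Yamanoi. Irregular singularities are handled by
reduction modulo $p$ and a theorem of Bitoun. Theorem~\ref{THM:C} is then proved
by building a tower of equivariant quotients. As in the proof of
\cite[Proposition 3.3]{CLPT}, the linear steps of the tower come from
finite-dimensional spaces of rational functions stable under the Lie algebra.

\section{Dense semigroups and complete parallelisms}\label{S:prelim}

We identify a dominant self-map $f$ with the endomorphism $\sigma=f^*$ of the
function field $K$. Note that $K$ is finite over $\sigma K$. We use freely that
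the geometric generic fiber of a family is isomorphic, as a scheme and together
with any finite set of algebraic data, to a very general complex fiber. For
differential Galois theory we refer to \cite{vdPS}, and for the theorems of Weil
and Rosenlicht on rational actions to \cite{PV}.

\subsection{Invariants}
\begin{lemma}\label{L:constant}
A subspace of $K^r$ stable under the componentwise action of a set of
endomorphisms of $K$ has a basis with invariant entries. The same holds for a set
of derivations and their constants.
\end{lemma}
\begin{proof}
Take the basis in reduced echelon form. For a basis vector $v$, the vector
$\sigma v-v$, or $\xi v$, lies in the subspace and vanishes at all pivots. Hence
it is zero.
\end{proof}

\begin{lemma}\label{L:moves}
Let $\Gamma$ be dense on $K$.
\begin{enumerate}
\item If $\Gamma$ acts by permutations on a finite set, the subsemigroup
$\Gamma_0$ acting trivially is dense.
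\item If $K'/K$ is finite Galois and all elements of $\Gamma$ extend to $K'$, the
semigroup of all their extensions is dense.
\item If $K'$ is the fixed field of the kernel of a representation $\rho$ of
$\Gal(\overline K/K)$ with finite image, then every endomorphism $\sigma$ with
$\sigma^*\rho\simeq\rho$ extends to $K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\varphi$ be fixed by $\Gamma_0$. If $\sigma$ and $\sigma'$ induce the
same permutation, choose $\tau\in\Gamma$ inducing its inverse. Then
$\tau\sigma\varphi=\varphi=\tau\sigma'\varphi$, so $\sigma\varphi=\sigma'\varphi$.
The orbit of $\varphi$ is therefore finite and is permuted by $\Gamma$. Its
symmetric functions are constant, and so is $\varphi$.

(2) The new semigroup contains $\Gal(K'/K)$.

(3) Extend $\sigma$ to an automorphism $\bar\sigma$ of $\overline K$. The
hypothesis gives $\bar\sigma^{-1}(\ker\rho)\bar\sigma\subset\ker\rho$, that is,
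$\bar\sigma K'\subset K'$.
\end{proof}

\subsection{Maps between complete parallelisms}
\begin{lemma}\label{L:extension}
Let $M=\Lambda\backslash G$ and $Q=\Lambda'\backslash G'$ carry complete
parallelisms. Let $\pi:M\dashrightarrow Q$ be a dominant rational map sending
$\g$ to $\g'$ through a homomorphism $\alpha$. Then $\pi$ is a morphism of the
form $\Lambda g\mapsto\Lambda'\gamma\alpha(g)$. It is a holomorphic fiber bundle,
and it is finite \'etale if $\dim M=\dim Q$.
\end{lemma}
\begin{proof}
The preimage in $G$ of the domain of $\pi$ is the complement of a proper analytic
subset, so it is connected. The formula holds locally on it for some $\gamma$,
hence everywhere on it. It gives a holomorphic extension of $\pi$ to $M$, which
is regular since $\pi$ is rational. An equivariant map of homogeneous spaces is a
fiber bundle.
\end{proof}

Suppose that $\Gamma$ acts on a variety by finite surjective morphisms. A nonempty
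reduced hypersurface $D$, possibly reducible, is \emph{totally invariant} if
$f^{-1}(D)\subset D$ for all $f\in\Gamma$. Counting components shows that then
$f^{-1}(D)=D$, and that $f^{-1}$ permutes the components of $D$.

\begin{lemma}\label{L:finite}
Let $\Gamma$ act by affine maps on a variety $Q$ with a complete parallelism, with
no totally invariant hypersurface. Suppose that the action extends to a finite
extension of $\C(Q)$, and let $\pi:M\to Q$ be the normalization in this
extension. Then $\pi$ is \'etale and $M$ has no totally invariant hypersurface.
\end{lemma}
\begin{proof}
Each $f\in\Gamma$ acts on $M$ and on $Q$ by finite morphisms of the same degree
$\delta$, and it is \'etale on $Q$. The ramification indices along a prime
divisor $F\subset M$ satisfy $e_\pi(F)=e_f(F)\,e_\pi(f(F))$. So the ramification
divisor of $\pi$, if nonempty, is totally invariant. Multiplying these equalities
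over its components shows that $e_f=1$ on each of them. By purity of the branch
locus, both assertions follow if we exclude a totally invariant $D\subset M$
along which every $f$ is generically unramified.

For such a $D$ we have $f_*D=\delta D$ as cycles. Hence $Z=\pi_*D=\sum m_iD_i$
satisfies $f_*Z=\delta Z$. So $f$ permutes the $D_i$ and
$\sum m_i\deg(f|_{D_i})=\delta\sum m_i$. Each degree is at most $\delta$, so all
are equal to $\delta$. This means that $f^{-1}(f(D_i))=D_i$. The support of $Z$
is thus totally invariant, a contradiction.
\end{proof}

\section{Invariant flat connections}\label{S:connections}

In this section $\Gamma$ is dense on $K=\C(X)$. A connection or a local system
defined on a dense Zariski open set is \emph{invariant} if, for each
$f\in\Gamma$, it is isomorphic to its pull-back by $f$ on some smaller dense
Zariski open set.

\subsection{Monodromy}
We use three known results. Let $U$ be smooth and quasi-projective, and let $\rho$
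be a linear representation of $\pi_1(U)$.
\begin{enumerate}
\item There is a dominant rational map with connected general fibers, the
Shafarevich map, which contracts a subvariety through a very general point if and
only if $\rho$ has finite image on its normalization \cite[Theorem 3.6]{Ko}. One
calls $\rho$ \emph{big} if this map is birational.
\item If $\rho$ is big and Zariski dense in a nontrivial connected semisimple
group, then $U$ is of log general type \cite[Theorem A]{CDY}.
\item A variety of log general type has finitely many dominant strictly rational
self-maps \cite{Ts}. Here \emph{strictly rational} means that the map becomes a
morphism after a proper birational modification of its source.
\end{enumerate}

\begin{prop}\label{P:monodromy}
An invariant local system has virtually solvable monodromy.
\end{prop}
\begin{proof}
Suppose not, and let $\mathbf H$ be the Zariski closure of the monodromy $\rho$.
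Pull-back by a dominant map does not change $\Lie(\mathbf H)$. So the local system
given by $\Lie(\mathbf H)$ modulo its radical is also invariant, and we may assume
that $\mathbf H^\circ$ is semisimple and nontrivial.

Let $\Pi$ be the image of $\rho$. For $f\in\Gamma$ we have
$\rho\circ f_*=\phi_f\circ\rho$ for an endomorphism $\phi_f$ of $\Pi$. By
Selberg's lemma there is a finite quotient of $\Pi$ whose kernel is torsion free
and lies in $\mathbf H^\circ$. The intersection of the kernels of all
homomorphisms from $\Pi$ to this finite group has finite index and is stable
under every $\phi_f$. So all elements of $\Gamma$ lift to the corresponding
cover. By Lemma~\ref{L:moves} we may assume that $\Pi$ is torsion free and
$\mathbf H$ is connected.

After shrinking, the Shafarevich map is a topological fiber bundle $U\to Y$ over
a smooth variety of positive dimension. The representation is trivial on the
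fibers, so it comes from a big representation $\tau$ of $\pi_1(Y)$. Each
$f\in\Gamma$ maps a very general fiber to a subvariety with finite monodromy,
hence into a fiber. Thus $\Gamma$ acts on $Y$ and $\tau$ is invariant.

Take a simple normal crossing compactification $\overline Y$ with boundary
components $B_i$. Near a stratum, the local monodromies $\gamma_i$ commute and
define a homomorphism $\Z^I\to\Pi$ with saturated kernel. Subdivide the cone
complex of the boundary so that the trace of each of these kernels is a union of
cones. After the corresponding smooth projective toroidal modification, a relation
$\prod_{i\in I}\gamma_i^{m_i}=1$ with all $m_i>0$ forces $\gamma_i=1$ for all
$i\in I$. Let $Y^+$ be the complement in $\overline Y$ of the $B_i$ with
$\gamma_i\neq1$. Then $\tau$ extends to $Y^+$ and remains big, so $Y^+$ is of log
general type.

The local monodromy at a divisorial valuation $\nu$ is
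$\prod\gamma_i^{\nu(B_i)}$. It is trivial if and only if $\nu$ has a center on
$Y^+$. If $f$ maps $\nu$ to $\nu'$, the monodromy at $\nu$ is conjugate to a
positive power of the monodromy at $\nu'$. As $\Pi$ is torsion free, one is
trivial if and only if the other is. Hence, on a resolution of $f$, the preimage
of the divisor $\overline Y\setminus Y^+$ lies over $\overline Y\setminus Y^+$. So
$f$ is strictly rational on $Y^+$. Therefore $\Gamma$ acts on $\C(Y)$ through a
finite group, which contradicts density.
\end{proof}

\subsection{Regularity along the fibers}
Let $\Omega$ be the space of closed rational $1$-forms fixed by $\Gamma$. By
Lemma~\ref{L:constant}, applied to linear relations, $\dim\Omega\leq\dim X$. The
operations (1) and (2) of Lemma~\ref{L:moves} can only enlarge $\Omega$. We call
$(K,\Gamma)$ \emph{saturated} if no sequence of them does so. Every pair can be
made saturated.

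\begin{prop}\label{P:regular}
Let $(K,\Gamma)$ be saturated and let $E$ be an invariant flat connection. Let
$a:X\dashrightarrow A$ be a dominant map such that all elements of $\Omega$ vanish
on its fibers. Then $E$ has regular singularities on a general fiber of $a$.
\end{prop}
\begin{proof}
Choose an affine open set $U$ with \'etale coordinates $x_i$, on which $E$ is free
of rank $r$ and has no poles, $a$ is a smooth morphism, and $\ker da$ has a basis
$v_1,v_2,\dots$. Choose a smooth compactification $\overline U$ with boundary
divisor $B$. Spread out these data over a finitely generated subring
$R\subset\C$. In what follows we enlarge and localize $R$ finitely many times. For
a closed point $s$ of $\Spec R$, of characteristic $p>r$, the index $s$ denotes
the geometric fiber.

The $p$-curvature $\psi$ of $E_s$ is $p$-linear, and the operators
$\psi_i=\nabla(\partial/\partial x_i)^p$ commute with each other and with
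$\nabla$. So the coefficients of $\det(T-\sum y_i\psi_i)$ are killed by all
derivations and are $p$-th powers. Thus there is a polynomial
\[
 \chi_s=T^r+b_1T^{r-1}+\dots+b_r,\qquad b_j\in H^0(U_s,\Sym^j\Omega^1),
\]
such that $\chi_s(T,v)^p=\det(T^p-\psi(v))$ for every vector field $v$. It has
three properties.

First, it has bounded poles. Each $\nabla(\partial/\partial x_i)$ raises the pole
order along $B$ by at most a constant $c$. So $\psi_i$ has poles of order at most
$cp$, and the coefficients of $\chi_s$ lie in $H^0(\overline U_s,rcB_s)$. We may
assume that this space is the reduction of $H^0(\overline U,rcB)$.

Second, it is invariant. In the finite-dimensional complex space of polynomials
with this bound on the poles, invariance under $\Gamma$ is equivalent to
invariance under finitely many elements $f_1,\dots,f_l$. Spread out these maps and
the isomorphisms $f_j^*E\simeq E$. As the $p$-curvature commutes with pull-back,
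$f_j^*\chi_s=\chi_s$.

Third, it has closed roots. Over the separable closure of the function field,
$\chi_s=\prod_j(T-\eta_j)$, where the $1$-forms $\eta_j$ are given by the joint
eigenvalues of the $\psi_i$. The union of their graphs is, up to the Frobenius
twist, the $p$-support of $E_s$. By \cite[Theorem 2.2.1]{Bi}, the $p$-support of a
holonomic module is Lagrangian for all closed points $s$ of a dense open subset of
$\Spec R$. So we may assume that the $\eta_j$ are closed.

We claim that $\chi_s(T,v_i)=T^r$ for all $i$ and all $s$ in a dense open set.
Otherwise the set of bad closed points is Zariski dense. Choose an ultrafilter on
it that contains the traces of all dense open sets. The ultraproduct of the
algebraic closures of the residue fields is algebraically closed, contains $R$, and
has the cardinality of the continuum. We identify it with $\C$ over $R$. By the
first property, the $\chi_s$ define a polynomial $\chi$ on $U$, and
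$\chi(T,v_i)\neq T^r$ for some $i$. By the second, $\chi$ is $\Gamma$-invariant.
By the third, $\chi=\prod(T-\eta_j)$ with closed forms $\eta_j$ over the
ultraproduct of the separable closures, which is a differential extension of $K$.
The coefficients of the $\eta_j$ are algebraic over $K$ and generate a finite
Galois extension. Every element of $\Gamma$ extends to it and permutes the
$\eta_j$. By saturation, $\eta_j\in\Omega$ for all $j$. Hence $\chi(T,v_i)=T^r$, a
contradiction.

The claim says that the $p$-curvature is nilpotent along the fibers of $a$. So the
pull-back of $E$ to any smooth curve mapping to a fiber of $a|_U$ has, once spread
out, nilpotent $p$-curvature at all closed points. Such a connection has regular
singularities by \cite[Theorem 13.0]{Ka}. Regularity can be tested on curves
\cite{De70}, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{THM:D}}
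Suppose that the Galois group of $E$ is not virtually solvable.

\emph{Step 1: reduction to a simple group.} Since $\sigma^*E\simeq E$, each
$\sigma\in\Gamma$ extends to the Picard--Vessiot field of $E$, hence to the
algebraic closure of $K$ in that field. By Lemma~\ref{L:moves} we may assume that
the Galois group is connected. It is then unchanged by finite extensions of $K$.
Its Lie algebra defines an invariant subconnection of $\End E$. The quotient of
this subconnection by its radical is a sum of simple connections, whose
isomorphism classes are permuted by $\Gamma$. Using Lemma~\ref{L:moves} again, we
may assume that $E$ is simple of rank $r>1$, that its Galois group $S$ is simple
and adjoint, and that $(K,\Gamma)$ is saturated.

\emph{Step 2: a quotient on which $\Gamma$ acts by translations.} There is a
rational map $a:X\dashrightarrow A$ to a connected commutative algebraic group
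such that a basis of $\Omega$ is the pull-back of invariant forms $\omega_i$; see
\cite{FW}. Indeed, a closed rational form is the sum of a logarithmic form, which
comes from a semi-abelian variety, a form coming from the universal vector
extension of the Albanese variety, and an exact form. After dividing $A$ by a
subgroup, we may assume that the $\omega_i$ do not all vanish on any connected
algebraic subgroup of positive dimension.

For $f\in\Gamma$, the map $b=a\circ f-a$ satisfies $b^*\omega_i=0$. So the
$\omega_i$ vanish on the connected algebraic subgroup generated by the differences
$b(x)-b(x')$, and $b$ is constant. Thus $\Gamma$ acts on $A$ by translations. Let
$A_0$ be their Zariski closure. By density $X\dashrightarrow A/A_0$ is constant, so
the closure of $a(X)$ is a coset of $A_0$. We may therefore assume that $a$ is
dominant and that the translations are Zariski dense. In particular $A$ has no
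totally invariant hypersurface. By Lemma~\ref{L:finite}, the algebraic closure $k$
of $\C(A)$ in $K$ is the function field of a finite \'etale cover of $A$. This
cover is again a commutative algebraic group on which $\Gamma$ acts by
translations. So we may assume $k=\C(A)$.

\emph{Step 3: descent to $A$.} By Proposition~\ref{P:regular}, the Galois group of
$E$ on a general fiber of $a$ is the Zariski closure of its monodromy. By
Proposition~\ref{P:monodromy} it is virtually solvable. The same then holds on the
geometric generic fiber.

Let $L$ be the Picard--Vessiot field of $E$ and let $k_L\subset L$ be the field of
constants of $\Der(K/k)$. It is stable under $S$ and under the lifts of derivations
of $k$. So $Kk_L$ corresponds to a normal subgroup of $S$, and equals $K$ or $L$.
In the first case $k_L=k$. Then $L\otimes_k\bar k$ is a Picard--Vessiot field for
the geometric generic fiber and $S$ acts faithfully on it, which is impossible. In
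the second case the connection relative to $k$ becomes trivial after an extension
of constants, so it is trivial. Its horizontal sections form a connection $E_0$ over
$k$ with $E=K\otimes_kE_0$. The connection $E_0$ is simple and invariant.

\emph{Step 4: conclusion.} Let $m,p_1,p_2:A\times A\to A$ be the sum and the
projections, and let $\tau_t$ be the translation by $t$. Consider the connection
$\Hom(p_1^*E_0,m^*E_0)$ on an open set where it has no poles. Its direct image by
$p_2$ is holonomic and is compatible with base change
\cite[Theorems 3.2.3 and 1.7.3]{HTT}. So, on a dense open subset of $A$, the
relative horizontal sections form a vector bundle $\mathcal L$ with a flat
connection, whose fiber at $t$ is the space of horizontal maps
$E_0\to\tau_t^*E_0$. This space has dimension one for a Zariski dense set of $t$.
Hence $\mathcal L$ has rank one, and evaluation gives a generic isomorphism
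$p_1^*E_0\otimes p_2^*\mathcal L\simeq m^*E_0$. Restricting to $\{x\}\times A$ for
a general $x$ gives $\mathcal L^{\oplus r}\simeq\tau_x^*E_0$. This contradicts the
simplicity of $E_0$. \qed

\subsection{Proof of Corollary \ref{C:consistent}}
There is a relation $\sum_{i\geq j}c_i\,(y\circ f^i)=0$ with $c_i\in K$ and
$c_j\neq0$. If $y\circ f^j$ is Liouvillian then so is $y$, because $K$ is algebraic
over $(f^j)^*K$. So we may assume $j=0$. The derivatives of all the $y\circ f^i$
span a finite-dimensional space $E$ over $K$, which carries a flat connection.
Composition with $f$ defines a horizontal map $f^*E\to E$. The relation shows that
it is surjective, hence bijective. By Theorem~\ref{THM:D}, $y$ lies in a
Picard--Vessiot extension with virtually solvable group. \qed

\section{Invariant parallelisms}\label{S:parallelisms}

Let $\g$ be a rational parallelism on $P$ and let $K=\C(P)$. Let $\Gamma$ be a
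dense semigroup commuting with $\g$. For use in Section~\ref{S:rigid} we also fix a
semigroup $\Delta\supset\Gamma$ of affine maps. For Theorem~\ref{THM:C} one can
take $\Delta=\Gamma$.

Let $k\supset\C$ be a subfield of $K$ stable under $\g$ and $\Delta$, and let
$\n\subset\g$ be the ideal of vector fields killing $k$. The subspace
$\Der(K/k)\subset\g\otimes K$ is stable under $\Gamma$, since a derivation killing
$\sigma k$ kills $k$. By Lemma~\ref{L:constant} it equals $\n\otimes K$. So $\g/\n$
is a parallelism on $k$. We call $k$ \emph{good} if this parallelism is complete on
a model $Q$ of $k$ such that $\pi_1(Q)$ is virtually nilpotent and $Q$ has no
totally $\Gamma$-invariant hypersurface. The field $\C$ is good. By
Lemma~\ref{L:finite}, so is any stable finite extension of a good field.

In the next three subsections, $k\neq K$ is good and algebraically closed in $K$.
Thus $\n\neq0$ and $K^{\n}=k$. Our goal is to enlarge $k$. We write $\rad$ for the
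radical of $\n$; it is an ideal of $\g$.

We will use the Wronskian criterion. If $v_1,\dots,v_r\in K$ are linearly
independent over $k$, there are elements $u_i$ of the enveloping algebra $U(\n)$
with
\begin{equation}\label{E:wronskian}
 \det(u_iv_j)\neq0 .
\end{equation}
This follows from Lemma~\ref{L:constant}, applied to the span of the vectors
$(uv_1,\dots,uv_r)$.

\subsection{Four types of extensions}
We say that $K/k$ is of type
\begin{itemize}
\item[(U)] if some $y\in K\setminus k$ satisfies $\n y\subset k$;
\item[(S)] if the $\n$-module $K$ contains a nontrivial finite-dimensional simple
$\n/\rad$-module;
\item[(T)] if some $t\in K\setminus k$ satisfies $\g t\subset kt$;
\item[(A)] if some holomorphic $1$-form on a smooth projective model of $K$ does not
vanish on $\n$.
\end{itemize}

\begin{lemma}\label{L:finitefunctions}
Let $W\subset K$ be a finite-dimensional $k$-subspace stable under $\Gamma$.
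\begin{enumerate}
\item Each element of $W$ generates an $\n$-module of finite dimension over $\C$.
\item If $W\not\subset k$, then $K/k$ is of type (U), (S) or (T).
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the complex vector space of $k$-linear maps $W\to K$ commuting
with $\Gamma$. It is an $\n$-module and contains the inclusion. Applying $\sigma$
to \eqref{E:wronskian} shows that $\sigma W$ spans $W$ over $k$. Hence the space of
$K$-linear relations among given elements of $\mathcal H$ is stable under $\Gamma$.
By Lemma~\ref{L:constant}, elements of $\mathcal H$ that are independent over $\C$
are independent over $K$. So $\dim_\C\mathcal H\leq\dim_kW$, which proves (1).

Call a finite-dimensional $\n$-module $V$ \emph{split} if $\Hom_{\n}(V,K)$ spans
$\Hom_\C(V,K)$ over $K$. This says that $V^*\otimes K$ is a trivial differential
module for $\n$. So the property passes to subquotients, duals and tensor products.
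The evaluations at elements of $W$ show that $\mathcal H$ is split. If
$W\not\subset k$, then $\n$ acts nontrivially on $\mathcal H$, and there are three
cases.

If $\mathcal H$ has a simple subquotient $V$ of dimension at least two, then $\rad$
acts on $V$ by scalars. So $\End V$ is a nontrivial split $\n/\rad$-module, and we
have type (S).

If $\mathcal H$ has a nontrivial character $\lambda$ as a subquotient, there is
$t\in K\setminus k$ with $\xi t=\lambda(\xi)t$ for $\xi\in\n$. For $\eta\in\g$, the
function $y=\eta t/t$ satisfies $\xi y=\lambda([\xi,\eta])$. Either one such $y$ is
not in $k$ and we have type (U), or we have type (T).

Otherwise $\mathcal H$ has a two-dimensional subquotient with $\xi e_1=0$ and
$\xi e_2=\lambda(\xi)e_1$, where $\lambda\neq0$. Take an equivariant map to $K$ that
does not kill $e_1$. The image of $e_2$ gives type (U).
\end{proof}

A finite Galois extension $k'/k$ is \emph{admissible} if every element of $\Delta$
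extends to it. We can then replace $k$ by $k'$, $K$ by the field $K\otimes_kk'$, and
$\Gamma$ and $\Delta$ by the semigroups of all extensions. All our hypotheses are
preserved, by Lemmas~\ref{L:moves} and~\ref{L:finite}.

\begin{prop}\label{P:types}
After an admissible extension, $K/k$ is of one of the four types.
\end{prop}
\begin{proof}
Assume the contrary. Let $F$ be a smooth projective model of the geometric generic
fiber of $P\dashrightarrow Q$.

\emph{Step 1: $b_1(F)=0$.} Consider the local system formed by the first cohomology
of the fibers of a smooth projective model. An element of $\Delta$ induces dominant
maps between general fibers, and these are injective, hence bijective, on $H^1$. So
the local system is invariant under $\Delta$. Its monodromy is virtually solvable by
Proposition~\ref{P:monodromy}. The identity component of its Zariski closure is
semisimple \cite[4.2.9]{De71}, so the monodromy is finite. By
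Lemma~\ref{L:moves}(3) it becomes trivial after an admissible extension. Then
$H^1(F)$ comes from the total space, by the global invariant cycle theorem
\cite[4.1.1]{De71}. As type (A) is excluded, $H^1(F)=0$.

\emph{Step 2: $\n$ is perfect.} Put $\widetilde K=K\otimes_k\bar k$. Since
$b_1(F)=0$, homologically trivial divisors on $F$ have principal multiples and forms
of the second kind are exact. So every closed rational $1$-form on $F$ can be
written as $\sum c_i\,dt_i/t_i+dy$. The element $\sum t_i\otimes c_i$ of
$(\widetilde K^*/\bar k^*)\otimes_\Z\bar k$ is determined by the residues. Call it
the logarithmic part of the form.

For $\lambda\in(\n/[\n,\n])^*$ let $\omega_\lambda$ be the relative form with
$\omega_\lambda(\xi)=\lambda(\xi)$ for $\xi\in\n$. It is closed. Let
$\Theta\subset(\widetilde K^*/\bar k^*)\otimes\Q$ be the smallest subspace such that
$\Theta\otimes\bar k$ contains the logarithmic parts of all the $\omega_\lambda$. It
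is finite-dimensional. The set of the $\omega_\lambda$ is mapped onto itself by
$\Gal(\bar k/k)$ and by every extension to $\widetilde K$ of an element of $\Delta$.
So the same is true of $\Theta$. The Galois representation $\Theta$ therefore has
finite image and is isomorphic to its pull-backs by $\Delta$. After an admissible
extension it is trivial, and by Hilbert's Theorem 90 it has a basis represented by
functions $t_i\in K^*$.

For $\sigma\in\Gamma$, a power of $\sigma t_i$ is a monomial in the $t_j$ times an
element of $k$. Hence the $k$-span of $1$ and the $\xi t_i/t_i$, $\xi\in\g$, is
stable under $\Gamma$. By Lemma~\ref{L:finitefunctions} it equals $k$. As type (T)
is excluded, $\Theta=0$. Thus $\omega_\lambda=dy$, and by taking a trace we may
assume $y\in K$. As type (U) is excluded, $\lambda=0$.

\emph{Step 3: contradiction.} Since $\n$ is perfect and nonzero, $\n/\rad$ is a
nonzero semisimple ideal of $\g/\rad$, hence a direct factor. So there is a
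homomorphism from $\g$ to a simple Lie algebra $\mathfrak s$ which is surjective on
$\n$. For a finite-dimensional $\mathfrak s$-module $V$, the formula
\[
 \nabla_\xi(v\otimes\varphi)=\xi v\otimes\varphi+v\otimes\xi\varphi,
 \qquad \xi\in\g,
\]
defines a flat connection on $V\otimes K$. It commutes with $1\otimes\sigma$ for
$\sigma\in\Gamma$, so it is invariant.

Let $V$ be simple. Semisimple connections stay semisimple under finite field
extensions, so the socle of $V\otimes K$ is stable under all the $1\otimes\sigma$. By
Lemma~\ref{L:constant} it has the form $V_0\otimes K$, and $V_0$ is a submodule. So
$V\otimes K$ is semisimple. Its endomorphisms are the $\g$-equivariant maps
$(\End V)^*\to K$. As type (S) is excluded, they are scalars. Thus $V\otimes K$ is
simple.

The Galois groups of these connections are the images of a single algebraic subgroup
$\mathcal G$ of the simply connected group of $\mathfrak s$. We have shown that
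$\mathcal G$ acts irreducibly on every simple $V$. By Theorem~\ref{THM:D}, applied to
a faithful module, $\mathcal G^\circ$ is solvable. The Lie--Kolchin theorem then gives
$\dim V\leq[\mathcal G:\mathcal G^\circ]$ for every simple $V$, which is absurd.
\end{proof}

\subsection{Extension across divisors}
\begin{lemma}\label{L:valuation}
For every prime divisor $D\subset Q$ there is a divisorial valuation ring
$\OO\subset K$ that is stable under $\g$ and satisfies $\OO\cap k=\OO_{Q,D}$.
\end{lemma}
\begin{proof}
Let $U$ be a smooth model of $K$ on which $\g$ and the map to $Q$ are regular. This
map is smooth, because $\g$ spans the tangent spaces of $Q$. If $D$ meets its image,
the local ring of a component of the preimage of $D$ has the required properties. So
only finitely many $D$ are bad.

Let $\sigma=f^*\in\Gamma$. If $\OO$ works for a component of $f^{-1}(D)$, then
$\sigma^{-1}(\OO)$ works for $D$. So the union of the bad divisors, if nonempty, is
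totally invariant. Since $k$ is good, it is empty.
\end{proof}

\begin{lemma}\label{L:bundle}
A finite-dimensional $k$-subspace $V\subset K$ stable under $\g$ is the generic fiber
of a vector bundle $\mathcal V$ on $Q$ on which $\g$ acts without poles.
\end{lemma}
\begin{proof}
Fix a basis $v_j$ of $V$. Outside finitely many prime divisors $D$ it spans a
$\g$-stable free sheaf. At each remaining $D$ take the $\OO_{Q,D}$-module $V\cap\OO$,
with $\OO$ as in Lemma~\ref{L:valuation}. It is $\g$-stable and spans $V$. If
$\sum c_jv_j$ belongs to it, then $\sum_jc_j\,u_iv_j\in\OO$ for the operators $u_i$ of
\eqref{E:wronskian}. Cramer's rule bounds the poles of the $c_j$, so the module is
finitely generated. These lattices define a $\g$-stable reflexive coherent sheaf
$\mathcal V$. A linear section of $\g\to\g/\n$ gives a connection on $\mathcal V$, so
$\mathcal V$ is locally free.
\end{proof}

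\subsection{The inductive step}
By an \emph{elementary fiber} we mean a quotient $\Phi\backslash N$, where $\Phi$ is
finite and $N$ is a vector group, an algebraic torus, an abelian variety or a
semisimple group, with the parallelism given by the left invariant vector fields. A
connected finite \'etale cover of an elementary fiber is elementary.

\begin{prop}\label{P:step}
If $K/k$ is of one of the four types, there is a good field $k_1$ with
$k\subsetneq k_1\subset K$. Its complete model $M\to Q$ has elementary general fibers.
\end{prop}
\begin{proof}
\emph{The field.} In each case we construct a field $k_1$ stable under $\g$ and
$\Delta$.

In type (U), let $V=\{y\in K:\n y\subset k\}$ and $k_1=k(V)$. The space $V$ has
dimension at most $1+\dim\n$ over $k$ and is stable under $\g$ and $\Delta$.

In type (S), consider the isotypic components in $K^{\rad}$ of the finite-dimensional
simple $\n/\rad$-modules. Each has finite dimension over $k$. Each is stable under
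$\g$, because $\g/\rad$ is the sum of $\n/\rad$ and its centralizer. An element of
$\Delta$ maps each of them into another. Let $k_1$ be the field they generate, and let
$V$ be a finite sum of them that generates it.

In type (T), let $k_1$ be generated by all $t$ with $\g t\subset kt$. This set is
stable under $\Delta$. Let $V$ be the $k$-span of finitely many such $t$ that generate
$k_1$.

In these three cases put $Y=\Spec\Sym\mathcal V$, with $\mathcal V$ as in
Lemma~\ref{L:bundle}. The algebra $\g$ acts on $Y$ by linear vector fields over
complete ones, so its flows are complete. There is an equivariant rational map
$P\dashrightarrow Y$ whose image has function field $k_1$.

Suppose finally that only type (A) occurs. Let $A$ be the Albanese variety of a smooth
projective model of $K$, and let $\omega_i$ be a basis of its holomorphic $1$-forms,
with dual vector fields $\partial_i$. The $k$-span of the functions $\omega_i(\xi)$,
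$\xi\in\g$, is stable under $\Gamma$, so they lie in $k$ by
Lemma~\ref{L:finitefunctions}. They also lie in each ring $\OO$ of
Lemma~\ref{L:valuation}, since $\omega_i$ is regular at the center of $\OO$. So they
are regular on $Q$. The vector fields $\xi+\sum\omega_i(\xi)\partial_i$ on
$Y=Q\times A$ are complete and invariant under $A$. They satisfy the bracket relations
of $\g$ along the image of $P$, hence everywhere. Let $k_1$ be the function field of
this image. It is stable under $\Delta$ by the universal property of $A$.

\emph{The model.} In all cases the group $G$ acts holomorphically on $Y$ and preserves
the Zariski closure of the image of $P$. Let $M$ be the set of smooth points of this
closure at which $\g$ spans the tangent space. It is Zariski open, dense and
$G$-invariant. So it is a complete model of $k_1$. By Lemma~\ref{L:extension},
$M\to Q$ is a fiber bundle. Its fibers are connected, as $k$ is algebraically closed in
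$k_1$. So they are orbits of $\n$.

On a general fiber of $Y$, the algebra $\n$ acts by translations of an affine space in
type (U), through a linear representation of $\n/\rad$ in type (S), diagonally in type
(T), and by translations of $A$ in type (A). The orbits in question are algebraic
subvarieties, so they are elementary.

In types (U) and (S) the kernel of $\pi_1(M)\to\pi_1(Q)$ is finite. In types (T) and
(A) the general fibers are cosets of a subtorus or of an abelian subvariety, which
cannot vary continuously. So $M$ is a principal bundle over a dense Zariski open subset
of $Q$, and the kernel is central. In all cases $\pi_1(M)$ is virtually nilpotent.

\emph{Hypersurfaces.} Let $D\subset M$ be totally invariant. Its components that do not
dominate $Q$ would form the preimage of a totally invariant hypersurface of $Q$, so
there are none. We construct a finite-dimensional $k$-space $W\subset k_1$, stable
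under $\Gamma$, containing a function with a pole along a component of $D$. Write $M_k$
for the generic fiber.

In type (A) take $W=H^0(M_k,\OO(2D))$. This works because $f^*D=D$ and $|2D|$ has no
base points on an abelian variety.

In the other types the geometric generic fiber has finite Picard group, and its units
are constants times characters. So there is $h\in k_1$ whose divisor on $M_k$ is a
positive multiple of $D$, and every unit $u$ of $M_k$ satisfies $\n u\subset ku$. Since
$\sigma h/h$ is a unit for $\sigma\in\Gamma$, the $k$-span $W$ of $1$ and the
$\xi h/h$, $\xi\in\n$, is stable under $\Gamma$. It contains a function with a pole
along $D$, because $\n$ spans the tangent spaces of the fibers.

Now take $w\in W$ with a pole along a component of $D$, and $\xi\in\n$ generically
transverse to this component. The functions $\xi^jw$ have poles of unbounded order.
This contradicts Lemma~\ref{L:finitefunctions}(1).
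\end{proof}

\subsection{Proof of Theorem \ref{THM:C}}
We prove a more precise statement.

\begin{thm}\label{T:tower}
There are a finite Galois extension $K'/K$, to which all elements of $\Delta$ extend,
and fields $\C=k_0\subset k_1\subset\dots\subset k_r=K'$ with the following properties.
Each $k_i$ is algebraically closed in $K'$ and is good for the semigroups of all
extensions of $\Gamma$ and $\Delta$. The maps $M_i\to M_{i-1}$ between the complete
models have elementary general fibers. The quotient $M_r/\Gal(K'/K)$ is a complete model
of $K$ with virtually nilpotent fundamental group.
\end{thm}
\begin{proof}
Start with $k=\C$. Apply Propositions~\ref{P:types} and~\ref{P:step}, and replace each
field constructed so far by its algebraic closure in the new $K$. By
Lemma~\ref{L:finite} these fields are good and the fibers remain elementary. The
transcendence degree of the last field has increased, so the process ends. The total
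extension $K'/K$ is Galois, because at each stage the Galois group of the previous
stages lies in $\Delta$ and therefore extends.

The group $\Gal(K'/K)$ acts regularly on $M_r$ by Lemma~\ref{L:extension}. It commutes
with the transitive action of $G$, so it acts freely. The parallelism descends to the
quotient and is complete there.
\end{proof}

\section{Rigid geometric structures}\label{S:rigid}

\subsection{From frames to parallelisms}\label{SS:frames}
The reduction in this subsection is the algebraic form of the usual prolongation
procedure; compare \cite{Gr,BC}. Let $\Gamma$ be dense on $X$. Each $f\in\Gamma$ lifts
to a rational self-map $f_l$ of $R_l$ commuting with $D_l$. Put $I_l=\C(R_l)^\Gamma$.
The group $D_l$ acts on $I_l$ with invariants $\C(X)^\Gamma=\C$. By the theorems of Weil
and Rosenlicht, $I_l$ is the function field of the target of an equivariant map
\[
 \phi_l:R_l\dashrightarrow H_l\backslash D_l .
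\]
The fiber $P_l$ of $\phi_l$ over the base point is a principal $H_l$-bundle over a dense
open subset of $X$. The field $I_{l-1}$ consists of the invariants in $I_l$ of the
kernel of $D_l\to D_{l-1}$. So, for compatible base points, $H_l$ maps onto $H_{l-1}$.

\begin{lemma}\label{L:type}
The semigroup $\Gamma$ preserves a rational rigid geometric structure if and only if
$\dim H_l$ is bounded.
\end{lemma}
\begin{proof}
The prolongations of an invariant structure factor through the $\phi_l$. So $H_l$ is
conjugate to a subgroup of their stabilizers, whose dimensions are bounded if the
structure is rigid. Conversely, if $\dim H_l$ is bounded, then for large $l$ the kernel
of $H_l\to H_{l-1}$ is finite. It is unipotent, hence trivial, and $\phi_l$ is rigid.
\end{proof}

\begin{lemma}\label{L:densefiber}
Let $P$ be a component of $P_l$. The subsemigroup $\Gamma_0$ of elements fixing every
component of $P_l$ is dense on $P$.
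\end{lemma}
\begin{proof}
Choose a subvariety $\Sigma\subset D_l$ that is generically finite and dominant over
$H_l\backslash D_l$. The base change of $\phi_l$ to $\Sigma$ is $P_l\times\Sigma$. Its
ring of rational functions is $\C(R_l)\otimes_{I_l}\C(\Sigma)$, whose
$\Gamma$-invariants are $\C(\Sigma)$. So the invariant rational functions on $P_l$ are
constant. Each $f_l$ permutes the components of $P_l$, because it commutes with the
transitive action of $H_l$ on them. Now extend a $\Gamma_0$-invariant function on $P$ by
zero and argue as in Lemma~\ref{L:moves}(1).
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}
Assume (1). By Lemma~\ref{L:type} we can choose $l$ with $\dim H_l=\dim H_{l-1}$. Let $J$
be the space of $(l-1)$-jets at $0$ of vector fields on $\C^n$. The canonical form
$\theta$ of $R_l$ takes values in $J$ and is invariant under all the $f_l$. Its kernel is
the tangent space to the fibers of $R_l\to R_{l-1}$, and $D_l$ transforms it by constant
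linear automorphisms of $J$.

Let $P$ and $\Gamma_0$ be as in Lemma~\ref{L:densefiber}. By the choice of $l$, $\theta$
is injective on $TP$. Its image in $J\otimes\C(P)$ is stable under $\Gamma_0$, so it has
the form $J_0\otimes\C(P)$ by Lemma~\ref{L:constant}. Let $\g$ be the space of vector
fields on $P$ on which $\theta$ is constant. A basis of $\g$ is a basis of $\Der\C(P)$,
and $\g$ is the space of all rational vector fields commuting with $\Gamma_0$. Hence $\g$
is a Lie algebra, and it is a rational parallelism.

Let $\Delta$ consist of the maps $u\mapsto f_l(u)a$, with $f\in\Gamma$ and $a\in H_l$,
that preserve $P$. They preserve the span of the components of $\theta|_P$, so they are
affine. Every $f\in\Gamma$ is induced by one of them. The semigroup $\Delta$ contains
$\Gamma_0$ and the stabilizer $H$ of $P$ in $H_l$. We have $\C(P)^H=\C(X)$, and
$\Lie(H)\subset\g$ because $H$ commutes with $\Gamma_0$. Theorem~\ref{T:tower} gives a
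complete model $M$ of $P$, on which $\Delta$ acts regularly by Lemma~\ref{L:extension}.
This proves (2) and the last assertion of the theorem.

Conversely, assume (2). Let $M^\circ\subset M$ be an open set on which the map to $X$ is
a smooth morphism. Take $x,y\in M^\circ$ and an automorphism $\alpha$ of $\g$ preserving
$\Lie(H)$. There is a unique holomorphic germ $(M,x)\to(M,y)$ satisfying
\eqref{E:affine}. It induces a germ of biholomorphism of $X$, whose $l$-jet depends
algebraically on $(x,y,\alpha)$. The general germs of all elements of $\Gamma$ arise in
this way. So the Zariski closure $Z$ of the union of the graphs of the $f_l$ has
dimension at most $\dim R_l+c$, where $c=2\dim M+\dim\operatorname{Aut}\g$ does not
depend on $l$.

If $a_1,\dots,a_r\in\C(R_l)$ are independent over $I_l$, then by Lemma~\ref{L:constant}
the vectors $(a_i\circ f_l)_i$, $f\in\Gamma$, span $\C(R_l)^r$. So no nonzero element of
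$\C(R_l)\otimes_{I_l}\C(R_l)$ vanishes on all the graphs. It follows that
$\dim Z\geq\dim R_l+\dim P_l$. Hence $\dim H_l\leq c$, and Lemma~\ref{L:type} gives (1).
\qed

\subsection{Proof of Theorem \ref{THM:B}}
Keep the notation of the first half of the previous proof, and take the tower of
Theorem~\ref{T:tower}. The lifts of $H$ to $M_r$ form an algebraic group $H'$, a finite
extension of $H$. It acts on each $M_i$, and $(K')^{H'}=\C(X)$. The fields $k_i\cap\C(X)$
are stable under $\Gamma$. Let $i$ be the first index for which this field is not $\C$. By
primitivity $\C(X)$ is algebraic over it. As $k_i$ is algebraically closed in $K'$, we get
\[
 k_i^{H'}=\C(X),\qquad k_{i-1}^{H'}=\C .
\]
So $H'$ has an open orbit in $M_{i-1}$. Let $q$ be a general point of this orbit, and let
$F=\Phi\backslash N$ be the fiber of $M_i$ over $q$. Then $\C(X)=\C(F)^{H'_q}$.

Let $\tilde f$ be an affine map of $M_i$ that preserves the fibration and induces a given
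$f\in\Gamma$. Since $\tilde f$ is dominant on $M_{i-1}$, there are $h_1,h_2\in H'$ such
that $h_2\tilde fh_1$ fixes $q$. Thus $f$ is induced by an affine self-map of $F$.

If $N$ is a vector group or is semisimple, the affine self-maps of $F$ are automorphisms
and form a linear algebraic group. Those preserving the subfield $\C(X)$ form a closed
subgroup. This subgroup acts rationally on $X$ and its image contains $\Gamma$. By the
theorems of Weil and Rosenlicht it acts transitively on a birational model of $X$. This is
case (1).

Otherwise $F$ is an algebraic torus or an abelian variety, and its affine self-maps are
isogenies followed by translations. The identity component of $H'_q$ acts by translations,
through a connected closed subgroup $F_0$. Put $A=F/F_0$. Then $\C(X)$ is the field of
invariants of a finite group acting on $A$. The field $\C(A)$ is the algebraic closure of
$\C(X)$ in $\C(F)$, so the affine maps inducing elements of $\Gamma$ descend to $A$. This
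is case (2). \qed

\end{document}
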